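\documentclass[english]{article}
\usepackage{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\an}[1]{\left\Vert #1\right\Vert_{\mathrm{abs}}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Counting Eulerian tours and computing non-symmetric, diagonally
dominant determinants in time almost $m+n^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We approximate the number of Eulerian tours of a directed graph with $n$
vertices and $m$ arcs within a factor $1+\epsilon$ in time
$\Ot(m+n^{3/2+\gamma}/\epsilon)$, for every fixed $\gamma>0$. Earlier
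methods take at least quadratic time, even on sparse graphs. Up to
logarithmic factors in a condition number, the same bound holds for
counting the arborescences of a weighted digraph and for the determinant of
any strictly diagonally dominant real matrix. Such running times were known
only in the symmetric case. Our algorithm starts from the preconditioned
determinants of Hunter, El Alaoui and Bayen. We add a localization theorem
for flows in Eulerian graphs, and a trace estimator for localized matrices
whose standard deviation decreases like the inverse of its cost.
\end{abstract}

\section{Introduction}

We study the problem of counting the Eulerian tours and the arborescences
of a directed graph with $n$ vertices and $m$ arcs. An arborescence with
root $o$ is a spanning tree whose arcs all point towards $o$, and its weight
is the product of the weights of its arcs. Call $d_v$ the weighted
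out-degree of $v$, and $L$ the Laplacian, which is $\diag(d)$ minus the
adjacency matrix. By Tutte's theorem \cite{Tutte}, the total weight of the
arborescences is $\det L_o$, where $L_o$ is $L$ without the row and the
column of $o$. If the graph is unweighted, connected and Eulerian
(in-degrees equal out-degrees), the BEST theorem \cite{BEST} gives the number
of Eulerian tours, up to rotation:
\begin{equation}
\det L_o\cdot\prod_v (d_v-1)!\label{eq:best}
\end{equation}

Both counts are obtained by evaluating this determinant (see for example
\cite{CreedCryan}). This takes $n^{\omega+o(1)}$ arithmetic operations with
fast matrix multiplication,%
\footnote{It is known that $2\le\omega<2.38$, and a recent preprint
\cite{OpenAI} announces $\omega\le9/4$.}
or $\OO(mn)$ with Wiedemann's method \cite{Wiedemann}. For undirected graphs,
a good approximation can be found in much less than quadratic time. To our
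knowledge, it has remained open whether this is possible for directed
graphs. We show that it is. For every fixed $\gamma>0$, our algorithm
\texttt{DirectedLogDet} approximates \eqref{eq:best} within a factor
$1+\epsilon$ in time%
\footnote{The notation $\Ot$ hides a power of $\log(m\kappa/\epsilon)$ whose
exponent depends only on $\gamma$. The condition number $\kappa$ is defined
in Section \ref{sec:note}. For Eulerian tours it is polynomial in $m$.}
\[
\Ot\left(m+n^{3/2+\gamma}\epsilon^{-1}\right).
\]
For constant $\epsilon$, this is subquadratic on sparse graphs, and it is
near-linear in the size of the input as soon as $m\ge n^{3/2+\gamma}$.

\subsection{Background}

Hunter, El Alaoui and Bayen \cite{HEB} use the preconditioners of fast linear
solvers to compute determinants. For a symmetric, diagonally dominant (SDD)
matrix $A$ and a sparser matrix $B$ close to it, they write
\begin{equation}
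\log\det A=\log\det B+\Tr\log\left(B^{-1}A\right),\label{eq:key}
\end{equation}
expand the last term in a series, and estimate it with random probe vectors
\cite{Hutchinson,BarryPace}. A chain of such steps gives $\log\det A$ with an
error $\epsilon n$ in near-linear time. For an error $\epsilon$, the number
of probes grows to about $n/\epsilon^2$.

This finer precision has since been studied for undirected graphs. For
constant $\epsilon$ and up to factors $n^{o(1)}$, spanning trees are counted
in time $n^2$ by Durfee, Peebles, Peng and Rao \cite{DPPR}, in time
$m+n^{15/8}$ by Chu et al.\ \cite{Chu}, and in time $m^{3/2}$ by Liu, Peng
and Yang \cite{LPY}. The bound $m+n^{3/2}$ was obtained for expanders by Li
and Sachdeva \cite{LiSachdeva}, and recently for all undirected graphs by Li
and Yang \cite{LiYang}. These algorithms work with effective resistances,
and they depend on symmetry.

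For directed graphs, there are near-linear algorithms for sparsification
\cite{Cohen17} and for linear systems \cite{Cohen18,AJSS}, and Anari
\cite{Anari} samples an Eulerian tour in time $\Ot(m^{3/2})$. Inserting a
directed solver in \eqref{eq:key} does not reduce the number of probes, so
the cost remains about $mn$.

We reduce this cost by using \emph{localization}: the matrices in the series
stay bounded when their entries are replaced by absolute values. For
electrical flows in undirected graphs this is a theorem of Schild, Rao and
Srivastava \cite{SRS}, which was applied to counting in \cite{LPY}. Our
directed version adapts the entropy approach to that theorem due to
Gurel-Gurevich, Nachmias and Sachdeva \cite{GNS}. Our trace estimator borrows
from probing \cite{TangSaad}, from the isolation of large entries by hashing
\cite{CCF} (used for resistances in \cite{LiSachdeva}), and from the
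bidirectional and randomized propagation of PageRank vectors \cite{LBG,Wang}.
Our sparse preconditioner follows the construction of \cite{Cohen17}.

\subsection{Applications}

The number of Eulerian tours of a de Bruijn graph measures the ambiguity of
a genome assembly \cite{KSP}. The total weight of the arborescences is the
partition function of non-projective dependency parsing \cite{Koo}. In
spatial statistics, the likelihood of an autoregression contains
$\det(I-\alpha P)$, where $|\alpha|<1$ and $P$ is a stochastic matrix that
need not be reversible \cite{BarryPace}. In each case, comparing two
instances whose values differ by a constant factor requires a multiplicative
approximation of a non-symmetric determinant.

\subsection{A note on conditioning\label{sec:note}}

Consider a real matrix $A$ with a positive diagonal. Its \emph{comparison
matrix} $\langle A\rangle$ has the same diagonal, and off-diagonal entries
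$-|A_{uv}|$. We call $A$ \emph{dominant} if $\langle A\rangle$ has an inverse
with non-negative entries. (These are the H-matrices with positive diagonal.)
The class contains the non-singular M-matrices, in particular $L_o$ when
every vertex can reach $o$. After changing the signs of some rows, it also
contains every matrix that is strictly diagonally dominant by rows or by
columns. We assume that we are given a bound
\[
\kappa\ge\max_u A_{uu}\cdot\left\Vert\langle A\rangle^{-1}\right\Vert,
\]
where $\Vert\cdot\Vert$ is the spectral norm. As in \cite{HEB,AJSS}, the
condition number enters the running time only through its logarithm.

We count operations on real numbers at unit cost. We assume that $n$ exceeds
a large constant and that $\log(\kappa/\epsilon)\le n$, since Gaussian
elimination is fast enough otherwise. High probability means probability
$1-n^{-c}$ for a large constant $c$.

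\subsection{Main results}

We apply \eqref{eq:key} in two ways. A chain of diagonal shifts computes the
determinant of a sparse matrix with $\Ot(\sqrt n/\epsilon)$ linear solves. A
sparse preconditioner then reduces every matrix to this case, and its
remainder is estimated with probes that each read only a small part of the
input.

\begin{theorem}\label{thm:main}
Fix $\gamma>0$. Given a dominant $n\times n$ matrix $A$ with $m$ non-zero
entries, the bound $\kappa$, and $\epsilon,\delta\in(0,1/2)$, one can compute
a number $z$ such that
\[
\mathbb{P}\left[\,|z-\log\det A|>\epsilon\,\right]\le\delta
\]
in time $\Ot\left((m+n^{3/2+\gamma}\epsilon^{-1})\log\delta^{-1}\right)$.
\end{theorem}

\begin{corollary}\label{cor:count}
Fix $\gamma>0$. The following quantities can be approximated within a factor
$1+\epsilon$, with high probability, in time
$\Ot(m+n^{3/2+\gamma}\epsilon^{-1})$.
\begin{enumerate}
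\item The number of Eulerian tours of any Eulerian directed multigraph. The
hidden factor is a power of $\log(m/\epsilon)$.
\item The total weight of the arborescences with root $o$ in a digraph with
positive weights, given a bound $t_{\mathrm{hit}}$ on the expected time for
the random walk to reach $o$ from any vertex. The hidden factor is a power of
$\log(mt_{\mathrm{hit}}/\epsilon)$.
\end{enumerate}
\end{corollary}

Section \ref{sec:trace} presents the trace estimator, which does not involve
diagonal dominance. Section \ref{sec:reduction} reduces the problem to
Eulerian graphs, and Section \ref{sec:first} gives a first algorithm, which
is enough for sparse inputs. Section \ref{sec:local} proves the localization
theorem, and Sections \ref{sec:sparse} and \ref{sec:count} prove the two
results above. The technical proofs are in the appendices.

\section{Preconditioned log-determinants under localization\label{sec:trace}}

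We write $|Y|$ for the entrywise absolute value of a matrix or a vector,
$\one$ for the all-ones vector and $e_u$ for the basis vectors. Inequalities
between vectors are entrywise.

\begin{definition}
\emph{Absolute norm.} The absolute norm $\an{Y}$ is the spectral norm of
$|Y|$.
\end{definition}

This norm is submultiplicative, and
$\Vert Y\Vert\le\an{Y}\le\sqrt N\,\Vert Y\Vert$ for $Y$ of order $N$. By the
Cauchy--Schwarz inequality, if $|Y|\one\le cd$ and $|Y|^T\one\le cd'$ for
positive vectors $d,d'$ and a scalar $c$, then
\begin{equation}
\an{\diag(d)^{-1/2}\,Y\diag(d')^{-1/2}}\le c.\label{eq:schur}
\end{equation}

We say that a matrix is \emph{listed} if we are given its non-zero entries.
It is \emph{implicit} if we are given a routine that multiplies a vector by
the matrix or by its transpose. With $k$ independent probes, the usual
estimator of the trace of a matrix of norm $1$ has a variance of order $N/k$,
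and each probe reads the whole matrix. A bound on the absolute norm improves
both points.

\begin{theorem}\label{thm:trace}
Fix $r\ge1$. Consider real matrices $Y_1,\dots,Y_r$ of order $N\ge2$ with
$\an{Y_i}\le1$. Each of them is either listed with at most $m$ entries, or
implicit with a routine of cost $T$. For every integer $k\ge2$, the algorithm
\texttt{LocalizedTrace} returns an unbiased estimator of
$\Tr(Y_r\cdots Y_1)$ with variance
\[
\OO\left(Nk^{-2}\log^2k\right),
\]
in expected time $\OO\left(m\log N+k(N\log N+T)\log^2k\right)$.
\end{theorem}

The algorithm uses a sampled product $\texttt{Mult}(Y,x,h)$, where $x$ is a
vector and $h\ge0$ is a vector of \emph{hints}. If $Y$ is implicit, it
returns $Yx$. If $Y$ is listed, it keeps each entry $(u,v)$ independently
with probability
\begin{equation}
p_{uv}=\begin{cases}
1 & \text{if }kh_u|Y_{uv}|\ge1,\\
\min\left(1,\,k|Y_{uv}x_v|\right) & \text{otherwise,}
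\end{cases}\label{eq:p}
\end{equation}
and returns the vector with coordinates
$\sum_{v:\,(u,v)\text{ kept}}Y_{uv}x_v/p_{uv}$. A \emph{pass} from a vector
$z$ with hints $h_1,\dots,h_r$ is the sequence
\[
x_0=z,\qquad x_i=\texttt{Mult}(Y_i,x_{i-1},h_i).
\]
It is \emph{plain} if all the hints are zero. A \emph{backward pass} from
$z'$ is a plain pass for the transposed product: $\hat y_r=z'$ and
$\hat y_{i-1}=\texttt{Mult}(Y_i^T,\hat y_i,0)$.

\begin{algorithm}
Algorithm \textbf{LocalizedTrace}($Y_1,\dots,Y_r,k$):

Set $q=\lceil C\log k\rceil$ for a large absolute constant $C$.

Draw $q$ independent uniform maps $\{1,\dots,N\}\to\{1,\dots,k\}$. Their $qk$
fibers are the \emph{buckets}.

for each bucket $b$:

~~Draw $q$ test vectors $t$ supported on $b$, with independent entries equal
to $0,1,-1$ with probabilities $\frac12,\frac14,\frac14$.

~~Run a plain pass from each test vector.

~~For $v\in b$, set $\sigma(v,b)$ to the largest $|(x_r)_v|$ among the tests
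with $t_v=0$, or to $0$ if there is none.

Assign each $v$ to a bucket $b(v)\ni v$ that minimizes $\sigma(v,b)$.

for each bucket $b$:

~~Draw $z$ with independent uniform signs on $b$ and zeros elsewhere.

~~Let $z'$ be the restriction of $z$ to $\{v:b(v)=b\}$.

~~Run a backward pass from $z'$, and set $h_i=\min(|\hat y_i|,q)$ entrywise.

~~Run a pass from $z$ with these hints, and set $s_b=z'^Tx_r$.

Return $\sum_b s_b$.

\caption{LocalizedTrace\label{alg:trace}}
\end{algorithm}

The first loop of Algorithm \ref{alg:trace} finds, for each index, a bucket
whose other members hardly interact with it. In the second loop, the backward
pass finds the entries to which the result is most sensitive, and these
entries are then used exactly. Theorem \ref{thm:trace} is proved in
Appendix~A. It gives the following form of \eqref{eq:key}.

\begin{corollary}\label{cor:precond}
Fix $l\ge1$ and let $\epsilon\in(0,1)$. Consider matrices $A,B$ of order $n$
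with $\det B>0$ and $A-B=\Phi^TX\Psi$, where $X$ is of order $N$ and is
listed with $m$ entries. Call $K=\Psi B^{-1}\Phi^T$ and assume that
\[
\an{X}\le2,\qquad\an{K}\le\Gamma,\qquad
\Vert XK\Vert\le\zeta\le\tfrac12,\qquad n\zeta^l\le\tfrac\epsilon2,
\]
with $\Gamma\ge1$. Suppose that we have an implicit matrix $K'$ of cost $T$
with $\Vert K'-K\Vert\le\epsilon/(8lN)$. Then $\log\det A-\log\det B$ can be
computed up to $\epsilon$, with probability at least $0.99$, in expected time
$m+\Gamma^l\sqrt N(N+T)/\epsilon$ times a power of $\log(N\Gamma/\epsilon)$.
\end{corollary}

\begin{proof}
We have $\det A/\det B=\det(I+B^{-1}\Phi^TX\Psi)=\det(I+XK)$, and
\[
\log\det(I+XK)=\sum_{j\ge1}\frac{(-1)^{j+1}}{j}\Tr\left((XK)^j\right).
\]
As $XK$ has rank at most $n$, the terms $j>l$ contribute at most
$n\zeta^l\le\epsilon/2$. Both $XK$ and $XK'$ have norm at most $1$, so
replacing $K$ by $K'$ moves the $j$-th trace by at most
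$2jN\Vert K'-K\Vert$. It moves the truncated series by at most $\epsilon/4$.
Moreover $\an{K'}\le2\Gamma$. For each $j\le l$, we apply Theorem
\ref{thm:trace} to $2j$ factors equal to $K'/(2\Gamma)$ and $X/2$ in turn.
Some $k$ of order $\Gamma^l\sqrt N\epsilon^{-1}\log(N\Gamma/\epsilon)$ gives
$\Tr((XK')^j)$ with a standard deviation of at most $\epsilon/(40l)$. By
Chebyshev's inequality, the total sampling error is at most $\epsilon/4$ with
probability $0.99$.
\end{proof}

\section{Eulerian sparsifiers as determinant preconditioners}

\subsection{Reduction to an Eulerian graph\label{sec:reduction}}

\begin{definition}
\emph{Doubly dominant matrix.} A matrix $B$ is doubly dominant of width $W$
if its off-diagonal entries are non-positive, its diagonal entries are at
most $W$, and $B\one\ge\one$, $B^T\one\ge\one$.
\end{definition}

For such matrices, $\Ot$ hides a power of $\log(nW/\epsilon)$. For
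$\lambda\ge0$, the matrix $(B+\lambda I)^{-1}$ is non-negative, as its
Neumann series shows. Its row and column sums are therefore at most
$1/(1+\lambda)$, and \eqref{eq:schur} gives
\begin{equation}
\an{(B+\lambda I)^{-1}}\le\frac1{1+\lambda}.\label{eq:resolvent}
\end{equation}

We associate to $B$ a weighted digraph on $\{0,1,\dots,n\}$. For distinct
$u,v\ge1$, its weights are
\begin{equation}
w_{uv}=|B_{uv}|,\qquad w_{u0}=(B\one)_u,\qquad w_{0u}=(B^T\one)_u.
\label{eq:graph}
\end{equation}
This graph is Eulerian, since the weights entering and leaving a vertex
$u\ge1$ both sum to $B_{uu}$. The matrix $B$ is its Laplacian $L$ without the
vertex $0$. We rely on two known solvers.

\begin{lemma}\label{lem:solver}
(From \cite{Cohen18}.) Given $B$ doubly dominant of width $W$ with $m$
non-zero entries, and $\nu\in(0,1/2)$, one can construct an implicit matrix
$Z$ with $\Vert Z-B^{-1}\Vert\le\nu$, with high probability. The construction
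and each product take time $m\log^{\OO(1)}(nW/\nu)$.
\end{lemma}

The solver of \cite{Cohen18} is stated for an Eulerian Laplacian. It runs a
fixed number of Richardson steps preconditioned by sparse triangular factors,
so it is a linear map, and it can be transposed at the same cost. To apply it
here, first delete the entries of $B$ of magnitude below $\nu/(2n)$, which
moves $B^{-1}$ by at most $\nu/2$. Then use the graph \eqref{eq:graph}, for
which $(B^{-1})_{uv}=(e_u-e_0)^TL^+(e_v-e_0)$ and the non-zero eigenvalues of
$(L+L^T)/2$ lie between $1$ and $2nW$.

\begin{lemma}\label{lem:msolver}
(Theorem 2 of \cite{AJSS}, with the solver of \cite{Cohen18}.) Consider
$M=I-P$ with $m$ non-zero entries, where $P\ge0$ has spectral radius less
than $1$, and a bound $\kappa\ge\Vert M^{-1}\Vert$. Given a vector $y$ and
$\nu\in(0,1/2)$, one can compute $x$ with
$\Vert Mx-y\Vert\le\nu\Vert y\Vert$, with high probability, in time
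$m\log^{\OO(1)}(n\kappa/\nu)$.
\end{lemma}

The next reduction combines the scaling of \cite{AJSS} with Gremban's double
cover \cite{Gremban}, a variant of which is used for determinants in
\cite{HEB}.

\begin{lemma}\label{lem:reduction}
Given a dominant matrix $A$, one can compute in time $\Ot(m)$, with high
probability, a number $c$ and two doubly dominant matrices $A_1,A_2$ such
that
\[
\log\det A=c+\log\det A_2-\log\det A_1.
\]
They have order at most $2n$, width $9n\kappa^2$, and at most $2m$ non-zero
entries.
\end{lemma}

\begin{proof}
Scale $A$ so that its largest diagonal entry is $1$. Then
$M=\langle A\rangle=I-P$ with $P\ge0$. Since $M^{-1}\ge0$, the spectral
radius of $P$ is less than $1$, and $M^{-1}=\sum_jP^j\ge I$. Lemma
\ref{lem:msolver} gives vectors $x,y$ such that all the entries of $Mx$ and
$M^Ty$ are in $[\frac12,\frac32]$. The entries of $x$ and $y$ are then in
$[\frac12,\frac32\sqrt n\kappa]$.

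Call $A'=4\diag(y)A\diag(x)$, whose determinant is a known positive multiple
of $\det A$. Write $A'=D-Q_-+Q_+$, where $D$ is the diagonal and
$Q_-,Q_+\ge0$ hold the negative and the positive off-diagonal entries. Set
\[
A_1=D-Q_--Q_+,\qquad
A_2=\begin{pmatrix}D-Q_-&-Q_+\\-Q_+&D-Q_-\end{pmatrix}.
\]
Their row sums are the numbers $4y_u(Mx)_u\ge1$ and their column sums are the
numbers $4x_u(M^Ty)_u\ge1$. The matrix $A_2$ acts as $A_1$ on the vectors
$(f,f)$ and as $A'$ on the vectors $(f,-f)$. Hence
$\det A_2=\det A_1\det A'$.
\end{proof}

\subsection{A first chain of preconditioners\label{sec:first}}

The simplest preconditioner for $B$ is a diagonal shift of $B$. It is no
sparser, but its remainder is localized by \eqref{eq:resolvent}. This is
enough to go below quadratic time on sparse inputs.

\begin{theorem}\label{thm:first}
Let $B$ be doubly dominant of width $W$ with $m$ non-zero entries, and let
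$\epsilon\in(0,1)$. Then $\log\det B$ can be computed up to $\epsilon$, with
probability at least $0.98$, in time $\Ot(m\sqrt n/\epsilon)$.
\end{theorem}

\begin{proof}
Consider the chain $B_j=B+(2^j-1)I$ for
$0\le j\le J=\lceil\log_2(32nW/\epsilon)\rceil$. Since
$\Vert B-I\Vert\le2W$, its last element satisfies
\[
\left|\log\det B_J-nJ\log2\right|
=\left|\log\det\left(I+2^{-J}(B-I)\right)\right|\le4nW2^{-J}\le\epsilon/8.
\]
We have $B_{j+1}^{-1}B_j=I-S_j$ with $S_j=2^jB_{j+1}^{-1}$, and
$\an{S_j}\le1/2$ by \eqref{eq:resolvent}. Call
\[
Y=\sum_{j=0}^{J-1}\sum_{i=1}^{l}\frac1iS_j^i,\qquad
l=\lceil\log_2(8nJ/\epsilon)\rceil.
\]
Applying \eqref{eq:key} along the chain, the truncation error is at most
$nJ2^{-l}\le\epsilon/8$. Thus $nJ\log2-\Tr Y$ is within $\epsilon/4$ of
$\log\det B$. Also $\an{Y}\le J$.

By Lemma \ref{lem:solver}, we replace each $S_j$ by an implicit matrix at
distance at most $\nu=\epsilon/(16nJ)$. This moves $S_j^i$ by at most
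$i\nu(3/4)^{i-1}$. We obtain an implicit matrix $Y'$ of cost $\Ot(m)$ with
$\Vert Y'-Y\Vert\le\epsilon/(4n)$, so that $|\Tr Y'-\Tr Y|\le\epsilon/4$ and
$\an{Y'}\le2J$. Theorem \ref{thm:trace} applies to $Y'/(2J)$ with $r=1$. For
some $k=\Ot(\sqrt n/\epsilon)$, it gives $\Tr Y'$ up to $\epsilon/2$ with
probability $0.99$.
\end{proof}

\subsection{Localization bounds on preconditioners\label{sec:local}}

For a sparse preconditioner $B$, the bound \eqref{eq:resolvent} is too weak,
because $A-B$ may have a norm of order $W$. We need to use the cancellations
between the entries of $B^{-1}$ at well connected vertices. The \emph{energy}
of $x\in\mathbb{R}^n$ is
\[
\mathcal{E}_B(x)=\sum_{u\ne v}|B_{uv}|(x_u-x_v)^2.
\]

\begin{definition}
\emph{Gradient.} A matrix $\Psi$ with $n$ columns is a gradient for $B$ if
each of its rows is a multiple of some $(e_u-e_v)^T$, and if
$\Vert\Psi x\Vert^2\le\mathcal{E}_B(x)$ for all $x$.
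\end{definition}

The pairs $(u,v)$ in this definition need not be arcs of the graph.

\begin{theorem}\label{thm:local}
Let $B$ be doubly dominant of width $W$, and let $\Phi,\Psi$ be gradients for
$B$. Then
\[
\an{\Psi B^{-1}\Phi^T}\le\Lambda,\qquad\text{where }
\Lambda=4+8\log(n+1)\log(W+1).
\]
\end{theorem}

\begin{proof}
Fix $\lambda\ge0$. Call $R=(B+\lambda I)^{-1}$ and
$\theta=1/(n(1+\lambda))$, and for each index $s$ consider the positive
vector $g^s=Re_s+\theta\one$. We first show that
\begin{equation}
\mathcal{E}_B\left(\sqrt{g^s}\right)\le\log(n+1).\label{eq:entropy}
\end{equation}
Write $g=g^s$, and extend it to the graph \eqref{eq:graph} by $g_0=\theta$.
For $u\ge1$,
\[
\sum_{v\ge0}w_{uv}(g_u-g_v)=(BRe_s)_u=(e_s-\lambda Re_s)_u\le(e_s)_u.
\]
We multiply by $\log(g_u/\theta)$, which is non-negative and vanishes at
$u=0$, and we sum. Since $R_{ss}\le1/(1+\lambda)$, we get
\[
\sum_{u,v\ge0}w_{uv}(g_u-g_v)\log(g_u/\theta)\le\log(g_s/\theta)\le\log(n+1).
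\]
The graph is Eulerian, so
$\sum_{u,v}w_{uv}(\varphi(g_v)-\varphi(g_u))=0$ for every function $\varphi$.
Adding this identity for $\varphi(t)=t\log(t/\theta)-t$ turns the left-hand
side into
\[
\sum_{u,v\ge0}w_{uv}\left(g_v\log\frac{g_v}{g_u}-g_v+g_u\right)
\ge\sum_{u,v\ge0}w_{uv}\left(\sqrt{g_u}-\sqrt{g_v}\right)^2,
\]
where we used $\log t\ge2(1-t^{-1/2})$. This proves \eqref{eq:entropy}.

Now consider a row $j$ of $\Psi$, with its pair $(u_j,v_j)$. As $\Psi\one=0$,
\[
(\Psi R)_{js}=(\Psi g^s)_j
=\left(\Psi\sqrt{g^s}\right)_j\left(\sqrt{g^s_{u_j}}+\sqrt{g^s_{v_j}}\right).
\]
For any vector $c$, the Cauchy--Schwarz inequality and \eqref{eq:entropy}
give
\[
\Big(\sum_jc_j|(\Psi R)_{js}|\Big)^2
\le2\log(n+1)\sum_jc_j^2\left(g^s_{u_j}+g^s_{v_j}\right).
\]
We sum over $s$. Since $\sum_sg^s_u=(R\one)_u+n\theta\le2/(1+\lambda)$, we
obtain
\[
\an{\Psi R}^2\le\frac{8\log(n+1)}{1+\lambda}.
\]
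The matrix $B^T$ is doubly dominant and has the same energy, so the same
bound holds for $\an{R\Phi^T}^2$. We insert these bounds in the identity
\[
B^{-1}=(B+WI)^{-1}+\int_0^W(B+\lambda I)^{-2}\,d\lambda.
\]
The integral contributes at most $8\log(n+1)\log(W+1)$. For the first term,
$\Vert\Psi e_u\Vert^2\le\mathcal{E}_B(e_u)\le2W$, and each row of $\Psi$ has
at most two non-zero entries. Hence $\an{\Psi}^2\le4W$, and likewise for
$\Phi$. By \eqref{eq:resolvent}, this term contributes at most $4$.
\end{proof}

\subsection{Sparse preconditioners\label{sec:sparse}}

The sparsifier of Cohen et al.\ \cite{Cohen17} splits the arcs into
expanders, samples inside each expander, and repairs the degrees. We need
more from it than a spectral approximation. In each expander the error has
zero row and column sums, so it factors through averages of gradients on both
sides. Theorem \ref{thm:local} then applies to the remainder.

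\begin{lemma}\label{lem:sparse}
There is an explicit $\rho=\Omega(\log^{-6}n)$, $\rho\le1$, with the
following property. Let $A$ be doubly dominant of width $W$, with $m$
non-zero entries, all of magnitude at least $\mu$. Given
$\eta\in(0,\rho/4]$, one can compute in time $m\log^{\OO(1)}(nW/\mu)$, with
high probability, a doubly dominant matrix $B$ of width $W$ and a
factorization
\[
A-B=\Phi^TX\Psi,
\]
where $X$ is of order $N=\OO(n\log n\log(2W/\mu))$, such that:
\begin{enumerate}
\item $B$ has $\OO(N\eta^{-2}\log n)$ non-zero entries, $X$ is listed with
$\OO(m+N)$ entries, and $\Phi,\Psi$ are implicit of cost $\OO(N)$.
\item $\Vert X\Vert\le4\eta$ and $\an{X}\le2$.
\item $\an{\Psi B^{-1}\Phi^T}\le2\Lambda/\rho$.
\end{enumerate}
\end{lemma}

This lemma is proved in Appendix~B. We take $\eta$ polynomially small, so
that a constant number of terms of the series is enough. The powers of
$\Lambda/\rho$ in Corollary \ref{cor:precond} then remain polylogarithmic.
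The steps are summarized in Algorithm \ref{alg:main}.

\begin{algorithm}
Algorithm \textbf{DirectedLogDet}($A,\epsilon$), for $A$ doubly dominant of
width $W$:

If $\epsilon<n^{-3/2}$, use Gaussian elimination.

Delete the entries of $A$ of magnitude below $\mu=\epsilon/(6n^2)$.

Set $\Gamma=2\Lambda/\rho$, $\eta=n^{-\gamma/2}/(8\Gamma)$ and
$l=\lceil5/\gamma\rceil+3$.

Compute $B,\Phi,X,\Psi$ with Lemma \ref{lem:sparse}.

Compute $z_1\approx\log\det B$ up to $\epsilon/3$ with Theorem
\ref{thm:first}.

Compute $z_2\approx\log\det A-\log\det B$ up to $\epsilon/3$ with Corollary
\ref{cor:precond}.

Return $z_1+z_2$.

\caption{The main algorithm\label{alg:main}}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduction}, it is enough to treat two doubly dominant
matrices of width $9n\kappa^2$, each with half of the allowed error. We
analyze Algorithm \ref{alg:main} on one such matrix $A$. If
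$\epsilon<n^{-3/2}$, Gaussian elimination takes time
$\OO(n^3)=\OO(n^{3/2}/\epsilon)$, so assume $\epsilon\ge n^{-3/2}$.

The deleted entries are off-diagonal, and the matrix remains doubly dominant
without them. They form a matrix of norm at most $n\mu$. Since
$\Vert A^{-1}\Vert\le1$, deleting them moves the log-determinant by at most
$2n^2\mu=\epsilon/3$.

Lemma \ref{lem:sparse} takes time $\Ot(m)$. It gives $N=\Ot(n)$ and a matrix
$B$ with $\Ot(n^{1+\gamma})$ non-zero entries. By Theorem \ref{thm:first},
computing $z_1$ takes time $\Ot(n^{3/2+\gamma}/\epsilon)$.

For $z_2$, call $K=\Psi B^{-1}\Phi^T$. We have $\an{K}\le\Gamma$ and
\[
\Vert XK\Vert\le4\eta\Gamma=\tfrac12n^{-\gamma/2}=:\zeta,\qquad
n\zeta^l\le\tfrac18n^{-3/2}\le\tfrac\epsilon8.
\]
The norms of $\Phi$ and $\Psi$ are at most $\sqrt W$ (see Appendix~B), so
Lemma \ref{lem:solver} provides a sufficiently precise $K'=\Psi Z\Phi^T$ of
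cost $T=\Ot(n^{1+\gamma})$. Corollary \ref{cor:precond} therefore applies
with precision $\epsilon/3$. As $\Gamma^l=\Ot(1)$, its expected time is
$\Ot(m+n^{3/2+\gamma}/\epsilon)$.

We stop any run that exceeds $100$ times these time bounds. By a union bound
over the steps and over the two matrices, a run finishes with an accurate
answer with probability at least $3/4$. The median of $\OO(\log\delta^{-1})$
independent runs is accurate with probability $1-\delta$.
\end{proof}

\subsection{Arborescences and Eulerian tours\label{sec:count}}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Call $P$ the transition matrix of the random walk, without the row and the
column of $o$. Then $L_o=\diag(d)(I-P)$. The matrix $(I-P)^{-1}$ is
non-negative, and its row sums are the expected times to reach $o$. Theorem
\ref{thm:main} applies to $I-P$ with $\kappa=\sqrt n\,t_{\mathrm{hit}}$, which
proves the second statement.

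For the first statement, we may assume that the graph is connected. By
\eqref{eq:best}, we only need to bound $t_{\mathrm{hit}}$. Call $t(u,v)$ the
expected time to reach $v$ from $u$. The stationary probability of $v$ is
$d_v/m$, so the expected return time to $v$ is
\[
\frac m{d_v}=1+\frac1{d_v}\sum_{\text{arcs }(v,u)}t(u,v).
\]
Hence $t(u,v)\le m$ for every arc $(v,u)$. Following a directed path from $o$
to $u$ backwards gives $t(u,o)\le mn$.
\end{proof}

\section*{Comments}

The bound for Eulerian tours holds for every input. For the arborescences of
a graph that is not Eulerian, $t_{\mathrm{hit}}$ may be exponential in $n$,
and on such graphs our bound does not improve on the exact methods. It is
$(m+n^{3/2+\gamma}/\epsilon)\,n^{o(1)}$ whenever
$\log(t_{\mathrm{hit}}/\epsilon)=n^{o(1)}$.

The factor $n^\gamma$ comes from bounding the absolute norm of $(XK)^j$ by
the product of the absolute norms. It is not needed when $m=\Ot(n)$, since
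Theorem \ref{thm:first} then gives $\Ot(n^{3/2}/\epsilon)$. We have not
removed it in general.

\section*{Appendix A: Proofs of Section \ref{sec:trace}}

Call $\Pi=Y_r\cdots Y_1$ and
\[
U_i=|Y_i|\cdots|Y_1|,\qquad V_i=|Y_r|\cdots|Y_{i+1}|,\qquad U_0=V_r=I.
\]
Any product $M$ of matrices $|Y_i|$ has norm at most $1$. Its entries are
thus in $[0,1]$, and $\one^TM\one$, $\Vert M\one\Vert^2$ and
$\Vert M^T\one\Vert^2$ are all at most $N$. Constants may depend on $r$.

\subsection*{A.1 Sampled products}

Given $x$ and $h$, the output of $\texttt{Mult}(Y,x,h)$ has mean $Yx$, and
the mean of its absolute value is at most $|Y||x|$. Its coordinates are
independent. By \eqref{eq:p}, the variance of the coordinate $u$ is at most
\begin{equation}
\frac1k\sum_{v:\;kh_u|Y_{uv}|<1}|Y_{uv}||x_v|.\label{eq:var}
\end{equation}
In a pass with fixed hints, the errors $\xi_i=x_i-Y_ix_{i-1}$ are therefore
martingale differences, and
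\begin{equation}
x_i-Y_i\cdots Y_1z=\sum_{j\le i}Y_i\cdots Y_{j+1}\,\xi_j.\label{eq:mart}
\end{equation}

\begin{lemma}\label{lem:pass}
For a pass from $z$ with any fixed hints, and for all $i$ and $u$,
\[
\E|x_i|\le U_i|z|,\qquad
\E\left(x_i-Y_i\cdots Y_1z\right)_u^2\le\frac rk\left(U_i|z|\right)_u.
\]
\end{lemma}

\begin{proof}
The first bound follows by induction on $i$. With \eqref{eq:var}, it gives
$\E(\xi_j)_v^2\le(U_j|z|)_v/k$. All the variables $(\xi_j)_v$ are
uncorrelated. The square of an entry of $Y_i\cdots Y_{j+1}$ is at most the
same entry of $|Y_i|\cdots|Y_{j+1}|$, because the latter is in $[0,1]$. So
each term of \eqref{eq:mart} contributes at most $(U_i|z|)_u/k$.
\end{proof}

\begin{lemma}\label{lem:cost}
Once the rows and the columns of a listed matrix $Y$ are sorted by decreasing
magnitude, $\texttt{Mult}(Y,x,h)$ takes expected time
\[
\OO\left(N\log N+k\,\one^T|Y||x|+k\,h^T|Y|\one\right).
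\]
\end{lemma}

\begin{proof}
The entries in the first case of \eqref{eq:p} form a prefix of each row, and
there are at most $kh^T|Y|\one$ of them. For the second case, we sample each
column with the probabilities $\min(1,k|Y_{uv}x_v|)$, and we discard the
entries that belong to the first case. These probabilities do not increase
along the column. We cut the column into blocks of sizes $1,2,4,\dots$ In
each block we select candidates with the largest probability of the block,
using geometric jumps, and we correct by rejection. The expected number of
candidates in a block is at most twice the sum of the probabilities in the
previous block.
\end{proof}

\subsection*{A.2 The choice of the buckets}

For $v\in b$, call $c(v,b)=\big(\sum_{s\in b,\,s\ne v}\Pi_{vs}^2\big)^{1/2}$.
This number is at most $1$.

\begin{lemma}\label{lem:buckets}
$\sum_v\E\,c(v,b(v))^2=\OO(q^2N/k^2)$.
\end{lemma}

\begin{proof}
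Fix $v$ and call $a_v=(U_r\one)_v$. The $q$ buckets that contain $v$ are
independent, and each of them contains any other index with probability
$1/k$. Call $\sigma^*(v,b)$ the score that exact products $\Pi t$ would give.
Call $\Delta_v$ the largest error $|(x_r-\Pi t)_v|$ among the tests with
$t_v=0$ in these $q$ buckets. Then $|\sigma(v,b)-\sigma^*(v,b)|\le\Delta_v$.
For such a test, $(U_r|t|)_v\le\sum_{s\in b,\,s\ne v}(U_r)_{vs}$, and this
sum has mean at most $a_v/k$. Summing Lemma \ref{lem:pass} over the $q^2$
tests gives
\[
\E\Delta_v^2\le rq^2a_v/k^2.
\]

The same sum bounds $\sigma^*(v,b)$. By Markov's inequality, except with
probability $2^{-q}$, one of the buckets has $\sigma^*(v,b)\le2a_v/k$.

In the other direction, fix a bucket $b\ni v$, and consider
$S=\sum_{s\ne v}\Pi_{vs}t_s$ for one test. We have $\E S^2=c(v,b)^2/2$. Since
$\E t_s^4\le3(\E t_s^2)^2$, we also have $\E S^4\le3(\E S^2)^2$. By the
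Paley--Zygmund inequality, $|S|\ge c(v,b)/2$ with probability at least
$1/12$. Independently, $t_v=0$ with probability $1/2$. So, except with
probability $q(23/24)^q$, all the $q$ buckets satisfy
$c(v,b)\le2\sigma^*(v,b)$.

For $C$ large enough, the two exceptional events have total probability at
most $k^{-2}$. Outside of them, the choice of $b(v)$ gives
$c(v,b(v))\le4a_v/k+4\Delta_v$. Hence
\[
\E\,c(v,b(v))^2\le\left(32a_v^2+32rq^2a_v+1\right)/k^2.
\]
We conclude with $\sum_va_v^2\le N$ and $\sum_va_v\le N$.
\end{proof}

\subsection*{A.3 The pass with hints}

\begin{lemma}\label{lem:hints}
For each bucket $b$, $\E\left(s_b-z'^T\Pi z\right)^2=\OO(qN/k^3)$.
\end{lemma}

\begin{proof}
Call $\beta$ the indicator vector of $b$, so that $|z'|\le|z|=\beta$, and
call $y_i=(Y_r\cdots Y_{i+1})^Tz'$. By \eqref{eq:mart}, the error is the sum
of the martingale differences $y_i^T\xi_i$. We fix $i$ and write
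$Y,y,\hat y,h,x$ for $Y_i,y_i,\hat y_i,h_i,x_{i-1}$. By the definition of the
hints,
\[
|y_u|\le h_u+|y_u-\hat y_u|+(|y_u|-q)_+.
\]
In every term of \eqref{eq:var}, we have
$h_u|Y_{uv}|\le M_{uv}:=\min(1/k,\,q|Y_{uv}|)$. Therefore
\begin{equation}
\E(y^T\xi_i)^2\le\frac3k\,\E\sum_{u,v}|x_v|\Big(h_uM_{uv}
+|Y_{uv}|(y_u-\hat y_u)^2+|Y_{uv}|(|y_u|-q)_+^2\Big).\label{eq:three}
\end{equation}

Call $f=U_{i-1}\beta$ and $g=V_i^T\beta$. We fix the buckets and the
assignment, and we average over the other random choices, from the last to
the first.
\begin{itemize}
\item Over the pass with hints, Lemma \ref{lem:pass} gives $\E|x|\le f$.
\item Over the backward pass, the same lemma gives $\E h\le g$ and
$\E(y_u-\hat y_u)^2\le rg_u/k$.
\item Over the signs, $y_u$ is a sum of independent signs whose coefficients
have Euclidean norm at most $1$. Hoeffding's inequality gives
$\mathbb{P}[|y_u|>t]\le2e^{-t^2/2}$, and so
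$\E(|y_u|-q)_+^2\le4e^{-q^2/2}\le k^{-2}$.
\end{itemize}
The right-hand side of \eqref{eq:three} is thus at most
\[
\frac3k\,\E\Big(\sum_{u,v}g_uf_vM_{uv}+\frac rk\,\beta^TU_r\beta
+\frac1{k^2}\,\one^TU_i\beta\Big),
\]
where only $\beta$ is random. We have
$\E\,\beta^TU_r\beta\le\E\Vert\beta\Vert^2=N/k$ and $\one^TU_i\beta\le N$.
The entries of $\beta$ are independent with mean $1/k$, so that
\[
\E\,g_uf_v\le\frac1k\sum_s(V_i)_{su}(U_{i-1})_{vs}
+\frac1{k^2}(V_i^T\one)_u(U_{i-1}\one)_v.
\]
We use $M_{uv}\le1/k$ with the first term and $M_{uv}\le q|Y_{uv}|$ with the
second:
\[
\E\sum_{u,v}g_uf_vM_{uv}\le\frac1{k^2}(V_i\one)^T(U_{i-1}^T\one)
+\frac q{k^2}\one^TU_r\one\le\frac{(1+q)N}{k^2}.
\]
Altogether $\E(y^T\xi_i)^2\le3(q+r+2)N/k^3$, and we sum over $i$.
\end{proof}

\subsection*{A.4 Proof of Theorem \ref{thm:trace}}

\begin{proof}
Write $z^b,z'^b$ for the vectors drawn for the bucket $b$. Given all of them,
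the $s_b$ are independent, and the mean of their sum is
\[
s^*=\sum_b(z'^b)^T\Pi z^b
=\Tr\Pi+\sum_v\sum_{s\in b(v),\,s\ne v}z^{b(v)}_vz^{b(v)}_s\,\Pi_{vs}.
\]
The signs are drawn after the assignment. The products $z^b_vz^b_s$ are
orthonormal when they are indexed by a bucket and an unordered pair, and each
of them occurs at most twice in the sum. Hence $\E s^*=\Tr\Pi$, and by Lemma
\ref{lem:buckets},
\[
\E(s^*-\Tr\Pi)^2\le2\sum_v\E\,c(v,b(v))^2=\OO(q^2N/k^2).
\]
By Lemma \ref{lem:hints}, the passes for the $qk$ buckets add
$\OO(q^2N/k^2)$ to the variance.

Sorting the listed matrices takes time $\OO(m\log N)$. There are $\OO(q^2k)$
passes, and each of them starts from a vector bounded in magnitude by the
indicator $\beta$ of a bucket. By Lemma \ref{lem:pass} and $\E\beta=\one/k$,
the two quantities $k\one^T|Y||x|$ and $kh^T|Y|\one$ of Lemma \ref{lem:cost}
have mean at most $N$ at every step. Each pass therefore takes expected time
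$\OO(N\log N+T)$.
\end{proof}

\section*{Appendix B: Proofs of Section \ref{sec:sparse}}

We use two known results.

\begin{lemma}\label{lem:expander}
(From \cite{SW}.) Given an unweighted graph with $m$ edges and
$\phi\in(0,1)$, one can partition its vertices into sets that induce
subgraphs of conductance at least $\phi$, with $\OO(\phi m\log^3m)$ edges
between the sets. The algorithm takes time $\OO(m\phi^{-1}\log^4m)$ and
succeeds with high probability.
\end{lemma}

\begin{lemma}\label{lem:bernstein}
(Matrix Bernstein inequality \cite{Trop}.) Consider independent centered
random matrices $Z_j$ with at most $n$ rows and $n$ columns. If
$\Vert Z_j\Vert$, $\Vert\sum_j\E Z_jZ_j^T\Vert$ and
$\Vert\sum_j\E Z_j^TZ_j\Vert$ are all at most $1/s$, then
$\mathbb{P}[\Vert\sum_jZ_j\Vert\ge\eta]\le2n\exp(-3s\eta^2/8)$ for
$\eta\in(0,1]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
\emph{Decomposition.} Write $A=D-Q$, where $D$ is the diagonal and $Q\ge0$.
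Split the entries of $Q$ into $\OO(\log(2W/\mu))$ classes, in each of which
they differ by a factor of at most $2$. We view a class as an unweighted
bipartite graph between rows and columns. We apply Lemma \ref{lem:expander}
with $\phi=\Theta(\log^{-3}n)$ small enough that at most half of the edges
are cut, and we repeat on the cut edges. When at most $n$ edges remain, each
of them forms a piece by itself.

Dropping isolated vertices, we obtain a decomposition $Q=\sum_HQ_H$ into
pieces of weighted conductance at least $\phi/2$. The numbers $n_H$ of
vertices of the pieces sum to $\OO(n\log n\log(2W/\mu))$. Set
$\rho=\phi^2/16$.

For a piece $H$, call $d=Q_H\one$, $d'=Q_H^T\one$ and $w=\one^Td$. Define
$\Phi_H$ and $\Psi_H$ as the matrices with rows
\[
\sqrt{d_u}\,(e_u-d/w)^T\quad(d_u>0)\qquad\text{and}\qquad
\sqrt{d'_v}\,(e_v-d'/w)^T\quad(d'_v>0).
\]
They can be applied in time $\OO(n_H)$. By Cheeger's inequality, the spectral
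gap of the piece is at least $(\phi/2)^2/2=2\rho$. Consider a vector $x$ as a
function on both sides of the piece. Centering the two sides separately can
only decrease its weighted variance, so
\begin{equation}
\sum_{u,v}(Q_H)_{uv}(x_u-x_v)^2
\ge2\rho\left(\Vert\Phi_Hx\Vert^2+\Vert\Psi_Hx\Vert^2\right).
\label{eq:poincare}
\end{equation}

\emph{Sampling.} To \emph{normalize} a matrix supported on the rows and the
columns of $H$ means to divide its entry $(u,v)$ by $\sqrt{d_ud'_v}$. Let $s$
be a large constant times $\eta^{-2}\log n$. We keep each entry of $Q_H$
independently with probability
\[
\min\left(1,\;s\,(Q_H)_{uv}\left(1/d_u+1/d'_v\right)\right),
\]
and we divide it by this probability. The expected number of kept entries is
at most $sn_H$.

When the probability is less than $1$, the normalized error on the entry is
at most $1/s$. Its variance is at most $(Q_H)_{uv}/(sd_u)$, and also at most
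$(Q_H)_{uv}/(sd'_v)$. By Lemma \ref{lem:bernstein}, the normalized error
matrix has norm at most $\eta$. Moreover, each such entry has a reweighted
value of at most $\min(d_u,d'_v)/s$. By Chernoff's bound, the row and column
sums are preserved within factors $1\pm\eta$, and $\OO(sn_H)$ entries are
kept. With high probability, all this holds for all the pieces.

We divide the sample by $1+\eta$. Its row sums now fall short of $d$ by
amounts between $0$ and $2\eta d$, and similarly for the columns. The two
deficits have the same total. We repeatedly pick a deficient row and a
deficient column, and we add the smaller of their deficits to the
corresponding entry. This takes at most $n_H$ steps, and it gives
$\tilde Q_H\ge0$ with the same row and column sums as $Q_H$.

Call $X_H$ the normalization of $\tilde Q_H-Q_H$. By \eqref{eq:schur}, the
division and the repair change the normalized sample by at most $\eta$ and
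$2\eta$ in norm. Hence $\Vert X_H\Vert\le4\eta$. Also $\an{X_H}\le2$, again by
\eqref{eq:schur}. Since $\tilde Q_H-Q_H$ has zero row and column sums,
\begin{equation}
\tilde Q_H-Q_H=\Phi_H^TX_H\Psi_H.\label{eq:factor}
\end{equation}

Set $B=D-\sum_H\tilde Q_H$. It has the same row and column sums as $A$, and
it is doubly dominant of width $W$. (A repair on the diagonal only decreases
a diagonal entry.) We stack the $\Phi_H$ into $\Phi$ and the $\Psi_H$ into
$\Psi$, we take $X$ block diagonal with blocks $X_H$, and we pad with zeros
so that $X$ is square. This proves the first two statements. Note also that
$\Vert\Phi_Hx\Vert^2\le\sum_ud_ux_u^2$, so $\Vert\Phi\Vert^2\le W$, and
likewise for $\Psi$.

\emph{Localization.} When we replace $Q_H$ by $\tilde Q_H$ in the left-hand
side of \eqref{eq:poincare}, the terms in $x_u^2$ and $x_v^2$ do not change.
By \eqref{eq:factor}, the total change is $-2(\Phi_Hx)^TX_H\Psi_Hx$, whose
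magnitude is at most $4\eta(\Vert\Phi_Hx\Vert^2+\Vert\Psi_Hx\Vert^2)$. Using
$4\eta\le\rho$ and summing over the pieces, we get
\[
\mathcal{E}_B(x)\ge\rho\left(\Vert\Phi x\Vert^2+\Vert\Psi x\Vert^2\right).
\]
Call $\Phi'$ the matrix that has a row $\sqrt{d_ud_v/w}\,(e_u-e_v)^T$ for each
piece and each ordered pair $(u,v)$ of rows of this piece. It is used only in
the analysis. We have $\Vert\Phi'x\Vert^2=2\Vert\Phi x\Vert^2$, so
$\sqrt{\rho/2}\,\Phi'$ is a gradient for $B$. Furthermore,
\[
\sqrt{d_u}\,(e_u-d/w)=\sum_v\sqrt{d_v/w}\cdot\sqrt{d_ud_v/w}\,(e_u-e_v).
\]
Thus $\Phi=\Sigma\Phi'$, where $\Sigma$ is non-negative and has unit rows
with disjoint supports. In particular $\an{\Sigma}\le1$. We define $\Psi'$ in
the same way from the columns. Theorem \ref{thm:local} gives
\[
\an{\Psi B^{-1}\Phi^T}\le\an{\Psi'B^{-1}\Phi'^T}\le2\Lambda/\rho.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

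\bibitem{BEST}
T.~van Aardenne-Ehrenfest and N.~G. de~Bruijn.
Circuits and trees in oriented linear graphs.
\emph{Simon Stevin}, 28:203--217, 1951.

\bibitem{AJSS}
A.~Ahmadinejad, A.~Jambulapati, A.~Saberi, and A.~Sidford.
Perron--Frobenius theory in nearly linear time: positive eigenvectors,
M-matrices, graph kernels, and other applications.
In \emph{SODA}, 2019. arXiv:1810.02348.

\bibitem{Anari}
N.~Anari.
Sampling directed Eulerian tours in $\tilde O(m^{3/2})$ time.
arXiv:2605.29566, 2026.

\bibitem{BarryPace}
R.~P. Barry and R.~K. Pace.
Monte Carlo estimates of the log determinant of large sparse matrices.
\emph{Linear Algebra and its Applications}, 289:41--54, 1999.

\bibitem{CCF}
M.~Charikar, K.~Chen, and M.~Farach-Colton.
Finding frequent items in data streams. In \emph{ICALP}, 2002.

\bibitem{Chu}
T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani, and J.~Wang.
Graph sparsification, spectral sketches, and faster resistance computation,
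via short cycle decompositions. In \emph{FOCS}, 2018.

\bibitem{Cohen18}
M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B. Rao, and
A.~Sidford.
Solving directed Laplacian systems in nearly-linear time through sparse LU
factorizations. In \emph{FOCS}, 2018.

\bibitem{Cohen17}
M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford, and
A.~Vladu.
Almost-linear-time algorithms for Markov chains and new spectral primitives
for directed graphs. In \emph{STOC}, 2017.

\bibitem{CreedCryan}
P.~Creed and M.~Cryan.
The number of Euler tours of a random directed graph. arXiv:1202.2156, 2012.

\bibitem{DPPR}
D.~Durfee, J.~Peebles, R.~Peng, and A.~B. Rao.
Determinant-preserving sparsification of SDDM matrices.
\emph{SIAM Journal on Computing}, 49(4), 2020.

\bibitem{Gremban}
K.~D. Gremban.
\emph{Combinatorial Preconditioners for Sparse, Symmetric, Diagonally
Dominant Linear Systems}. PhD thesis, Carnegie Mellon University, 1996.

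\bibitem{GNS}
O.~Gurel-Gurevich, A.~Nachmias, and S.~Sachdeva.
A tight bound on localization of electrical flows. Preprint, 2026.

\bibitem{HEB}
T.~Hunter, A.~El~Alaoui, and A.~M. Bayen.
Computing the log-determinant of symmetric, diagonally dominant matrices in
near-linear time. arXiv:1408.1693, 2014.

\bibitem{Hutchinson}
M.~F. Hutchinson.
A stochastic estimator of the trace of the influence matrix for Laplacian
smoothing splines.
\emph{Communications in Statistics: Simulation and Computation}, 18(3), 1989.

\bibitem{KSP}
C.~Kingsford, M.~C. Schatz, and M.~Pop.
Assembly complexity of prokaryotic genomes using short reads.
\emph{BMC Bioinformatics}, 11:21, 2010.

\bibitem{Koo}
T.~Koo, A.~Globerson, X.~Carreras, and M.~Collins.
Structured prediction models via the matrix-tree theorem.
In \emph{EMNLP-CoNLL}, 2007.

\bibitem{LiSachdeva}
L.~Li and S.~Sachdeva.
A new approach to estimating effective resistances and counting spanning
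trees in expander graphs. In \emph{SODA}, 2023.

\bibitem{LiYang}
R.-H. Li and Y.~Yang.
An $m+n^{3/2}$ algorithm for counting spanning trees by
$\ell_1$-regularized resistance. arXiv:2609.03574, 2026.

\bibitem{LPY}
Y.~P. Liu, R.~Peng, and J.~Yang.
Approximate spanning tree counting from uncorrelated edge sets.
arXiv:2505.14666, 2025.

\bibitem{LBG}
P.~Lofgren, S.~Banerjee, and A.~Goel.
Personalized PageRank estimation and search: a bidirectional approach.
In \emph{WSDM}, 2016.

\bibitem{OpenAI}
OpenAI.
An upper bound of $9/4$ for the matrix multiplication exponent.
Preprint, github.com/openai/math, 2026.

\bibitem{SW}
T.~Saranurak and D.~Wang.
Expander decomposition and pruning: faster, stronger, and simpler.
In \emph{SODA}, 2019.

\bibitem{SRS}
A.~Schild, S.~Rao, and N.~Srivastava.
Localization of electrical flows. In \emph{SODA}, 2018.

\bibitem{TangSaad}
J.~M. Tang and Y.~Saad.
A probing method for computing the diagonal of a matrix inverse.
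\emph{Numerical Linear Algebra with Applications}, 19(3):485--501, 2012.

\bibitem{Trop}
J.~A. Tropp.
User-friendly tail bounds for sums of random matrices.
\emph{Foundations of Computational Mathematics}, 12:389--434, 2012.

\bibitem{Tutte}
W.~T. Tutte.
The dissection of equilateral triangles into equilateral triangles.
\emph{Proceedings of the Cambridge Philosophical Society}, 44:463--482, 1948.

\bibitem{Wang}
H.~Wang, Z.~Wei, J.~Gan, S.~Wang, and Z.~Huang.
Personalized PageRank to a target node, revisited. In \emph{KDD}, 2020.

\bibitem{Wiedemann}
D.~H. Wiedemann.
Solving sparse linear equations over finite fields.
\emph{IEEE Transactions on Information Theory}, 32(1):54--62, 1986.

\end{thebibliography}

\end{document}
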